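\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\rsum}{\sideset{}{'}\sum}
\newcommand{\power}[1]{[\![#1]\!]}

\begin{document}

\title{A Frobenius structure on the quantum cohomology of Calabi--Yau varieties}
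\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the small quantum connection of a smooth projective Calabi--Yau variety, of any dimension $n$, has a $p$-adic Frobenius structure whose constant term is given by the $p$-adic Gamma class. For $p>n$ it is a Fontaine--Laffaille module. This was known for threefolds, where it amounts to the integrality of genus-zero Gopakumar--Vafa invariants. Our argument has parallels with the mechanism by which Perutz--Sheridan obtain integer counts of discs, but concerns spheres with two marked points, where cyclic symmetries survive and give rise to the Frobenius.
\end{abstract}

\maketitle

\section{Introduction}

We prove a $p$-adic integrality theorem for the genus-zero descendant Gromov--Witten invariants of a Calabi--Yau variety. Section \ref{sec:main} states it as a system of congruences. Section \ref{sec:frob} explains its meaning: the quantum connection has the arithmetic structure that the Gauss--Manin connection of a mirror family over $\Z_p$ would have. No mirror is assumed to exist.

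\subsection{The integrality theorem}\label{sec:main}

Let $X$ be a connected complex manifold of dimension $n$, satisfying:
\begin{itemize}
\item[] \textbf{(Projective)} $X$ is a smooth projective variety;
\item[] \textbf{(Calabi--Yau)} $c_1(TX)=0$ in $H^2(X;\Q)$.
\end{itemize}
Fix a prime $p$. We set $H_j:=H^{2j}(X;\Q_p)$ and $H:=\bigoplus_j H_j$, and let $H^\circ\subset H$ be the image of $H^{\mathrm{even}}(X;\Z_p)$. `Degree' always refers to the index $j$, and $\deg$ is the operator acting on $H_j$ by $j$. Let $\NE\subset H_2(X;\Z)/\text{torsion}$ be the monoid of effective curve classes.

The two-point descendant invariants define an operator $L(Q,z)$ on $H$, by
\[
\int_X\alpha'\cdot L(Q,z)\alpha=\int_X\alpha'\alpha+\sum_{\beta\in\NE\setminus 0}\ \sum_{k\ge0}\frac{Q^\beta}{z^{k+1}}\langle\alpha'\psi^k,\alpha\rangle_{0,2,\beta}.
\]
For $j\ge2$, let $\zeta_p(j):=\lim_{N\to\infty}\zeta(j-(p-1)p^N)\in\Q_p$ be the $p$-adic zeta value. The \emph{$p$-adic Gamma class} is
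\[
\Gamma_p(X):=\exp\Big(\sum_{j\ge2}(j-1)!\,\zeta_p(j)\,\kappa_j\Big),\qquad \kappa_j:=\ch_j(T^*X).
\]
It is the usual Gamma class with each $\zeta(j)$ replaced by $\zeta_p(j)$. Writing $Q^p$ for the substitution $Q^\beta\mapsto Q^{p\beta}$, we define
\begin{equation}\label{eq:T}
T:=L(Q,1)^{-1}\circ\Gamma_p(X)\circ L(Q^p,p)\ \in\ \mathrm{End}(H)\power{\NE}.
\end{equation}

\begin{thm}\label{thm:main}
If $p>n$, then every coefficient of $T$ preserves $H^\circ$. For arbitrary $p$, there is a constant $C$ such that every coefficient of $p^CT$ preserves $H^\circ$.
\end{thm}

The inverse of $L(Q,z)$ is the adjoint of $L(Q,-z)$. So for $p>n$, the theorem says that
\begin{equation}\label{eq:cong}
\int_X\Gamma_p(X)\cdot L(Q,-1)\alpha'\cdot L(Q^p,p)\alpha\ \in\ \Z_p\power{\NE}\qquad\text{for all }\alpha,\alpha'\in H^\circ.
\end{equation}

\begin{rmk}
Let $n=3$ and $\alpha=\alpha'=1$, and let $N_\beta$ be the genus-zero invariant without insertions. Then \eqref{eq:cong} is the series
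\[
-\zeta_p(3)\chi(X)+2\sum_{\beta\ne0}\big(N_\beta-p^{-3}N_{\beta/p}\big)Q^\beta .
\]
Its integrality expresses the $p$-integrality of the genus-zero Gopakumar--Vafa invariants. For the quintic and $p=3$, the constant term is not integral, so the hypothesis $p>n$ cannot be weakened to $p\ge n$. For $n\ge4$ the congruences involve products of invariants. For $n\ge5$ the zeta values also enter their non-constant terms.
\end{rmk}

\begin{rmk}
The same formulae define $T$ on odd cohomology. The operator $T$ for the product of $X$ with an elliptic curve is $T\otimes\mathrm{id}$. Applying the theorem to this product extends it to odd cohomology, with $p>n$ replaced by $p>n+1$.
\end{rmk}

\subsection{Frobenius structures}\label{sec:frob}

Let $\cH:=H^\circ\otimes\Z_p\power{\NE}$, and let $F^i\subset\cH$ be the span of the classes of degree $\le n-i$. For $h\in H^2(X;\Z)$, the quantum connection is $\nabla_h:=\partial_h+h*$, where $\partial_hQ^\beta=(h\cdot\beta)Q^\beta$ and $*$ is the small quantum product. Let $\sigma$ be the substitution $Q\mapsto Q^p$.

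\begin{defn}
A \emph{Frobenius structure} is a $\sigma$-linear endomorphism $\varphi$ of $\cH[1/p]$, whose image generates $\cH[1/p]$, and which satisfies:
\begin{itemize}
\item[] \textbf{(Horizontal)} $\nabla_h\circ\varphi=p\,\varphi\circ\nabla_h$ for all $h$.
\end{itemize}
It makes $\cH$ a (logarithmic) \emph{Fontaine--Laffaille module} if $\nabla_hF^i\subset F^{i-1}$ for all $h$ and $i$, and:
\begin{itemize}
\item[] \textbf{(Strongly divisible)} the sets $p^{-i}\varphi(F^i)$ lie in $\cH$, and together generate it.
\end{itemize}
\end{defn}

The condition \textbf{(Horizontal)} is easy to solve over $\Q_p\power{\NE}$. The difficulty lies in bounding the denominators.

\begin{cor}\label{cor:FL}
For every $p$, there is a unique Frobenius structure with constant term $\Gamma_p(X)\circ p^{n-\deg}$, namely $\varphi=T\circ p^{n-\deg}\circ\sigma$. If $p>n$, it makes $\cH$ a Fontaine--Laffaille module, and the $p$-curvature of the quantum connection is
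\begin{equation}\label{eq:katz}
\nabla_h^p-\nabla_h\equiv-\,T\circ\sigma(h*)\circ T^{-1}\pmod p.
\end{equation}
\end{cor}

Equation \eqref{eq:katz} is the mirror of Katz's formula relating $p$-curvature to the Kodaira--Spencer class \cite{Katz}.

\subsection{Where the integrality comes from}\label{sec:why}

Perutz and Sheridan define the relative Fukaya category of a Calabi--Yau variety over the integers by combining two observations \cite{PS}. First, their discs carry $\ell$ auxiliary marked points, and they count $\Sym(\ell)$-orbits. This gives the right answer because a disc with a boundary marked point has no finite symmetries. Second, the remaining symmetries come from spheres, and these sweep out a set of real codimension four, as in \cite{HS}.

Both observations have analogues for spheres with two distinguished points. Such a sphere can be rotated, so $\Sym(\ell)$ no longer acts freely. We therefore count orbits by taking $\Sym(\ell)$-invariants in sheaf cohomology, which is Givental's permutation-equivariant quantum $K$-theory. The resulting integers are the Taylor coefficients of rational functions of a variable $q$. Rotations of order $m$ produce poles at the primitive $m$th roots of unity. These poles are governed by $L(Q^m,mz)$, deformed by a bulk class $\tau$.

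If $\tau$ were zero, the poles of order $m=p,p^2,\ldots$ would be unchanged by $(Q,q)\mapsto(Q^p,q^p)$, up to a factor which interpolates the Gamma class. Cancelling them would leave an integral function with a single pole in the $p$-adic residue disc of $q=1$, and its leading term would be $T$.

We make $\tau$ vanish by choosing the constraint $t$ at the auxiliary marked points, and must then prove that this $t$ is integral. Here the codimension is essential. It forces $t$ and $\tau$ to have degree $d\ge2$, and we use both that $k^{d-2}$ is an integer and that $p^{d-1}-1$ is a $p$-adic unit. The same codimension appears in \cite{PS}, but we use none of its theorems.

\subsection{Relation to other work}

Kontsevich--Schwarz--Vologodsky \cite{KSV} explained the integrality of instanton numbers by the Frobenius on a mirror family. The appearance of $p$-adic zeta values in its constant term was studied in \cite{Sh,COS,BV}. These works start from an algebraic family or its Picard--Fuchs equation.

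On the Gromov--Witten side, Ionel--Parker \cite{IP} proved the Gopakumar--Vafa integrality conjecture, including the higher-dimensional version for genus-zero primary invariants. Bai--Pomerleano--Seidel \cite{BPS} introduced the $p$-adic Gamma class as the conjectural constant term of a Frobenius structure in the monotone case. The closest result to ours is that of Bai--Lee--Pomerleano \cite{BLP}. They obtain the Fontaine--Laffaille structure and the analogue of Katz's formula for Calabi--Yau threefolds with $p>3$, and conjecture extensions to more general targets. We settle the existence of this structure for projective Calabi--Yau varieties of every dimension. As far as we know, for $n\ge4$ it was previously accessible only in cases where the quantum connection can be computed, for example from a mirror. We do not treat non-projective symplectic manifolds, or quantum Steenrod operations.

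Our main input is the adelic characterization of quantum $K$-theory, due to Givental--Tonita and Givental \cite{GT,G2}. Chou--Lee \cite{CL} used it to reprove genus-zero Gopakumar--Vafa integrality. The idea of obtaining a Frobenius structure by cancelling poles at roots of unity and letting $q\to1$ appears in the work of Smirnov and Koroteev--Smirnov on quiver varieties \cite{Sm,KS}. Finally, the integral Fukaya category of \cite{PS} was applied to a different integrality question, concerning mirror maps, in \cite{GHHPS}.

\subsection{Outline}

Section \ref{sec:dim} contains the dimension count. Section \ref{sec:glue} constructs rational functions of $q$ whose poles are prescribed by Gromov--Witten invariants. Section \ref{sec:orbits} identifies one family of these with counts of orbits. That family does not contain the point $\tau=0$, because of a contribution from the Todd class, which Section \ref{sec:todd} removes. Section \ref{sec:proof} proves Theorem \ref{thm:main} and Corollary \ref{cor:FL}.

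\section{Holomorphic spheres}\label{sec:dim}

Let $\fn_d\subset\mathrm{End}(H)$ consist of the operators raising degree by at least $d$, and let $\fn:=\fn_1$. A subscript $d$ denotes the component of degree $d$ of a class or an operator. Classes act by cup product. We often omit the coefficient ring from notation such as $1+\fn$.

For a class $\tau$ with coefficients in a $\Q_p$-algebra, define
\[
\int_X\alpha'\cdot L(\tau;Q,z)\alpha=\int_X\alpha'\alpha+\sum_{(\beta,\ell)\neq(0,0)}\ \sum_{k\ge0}\frac{Q^\beta}{\ell!\,z^{k+1}}\langle\alpha'\psi^k,\alpha,\tau,\ldots,\tau\rangle_{0,\ell+2,\beta}.
\]
Thus $L(0;Q,z)=L(Q,z)$ and $L(\tau;0,z)=e^{\tau/z}$. The divisor equation and the topological recursion relation give the standard identity
\begin{equation}\label{eq:qde}
z\,\partial_hL(Q,z)+h\cup L(Q,z)=L(Q,z)\circ(h*).
\end{equation}

\begin{lem}\label{lem:dim}
Let $\tau\in H_{\ge2}$.
\begin{enumerate}
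\item The operator $L(\tau;Q,z)$ lies in $1+\fn$, and is polynomial of degree $\le n$ in $\tau$ and in $1/z$. For $m\ne0$,
\[
m^{\deg}\,L(\tau;Q,mz)\,m^{-\deg}=L(m^{\deg-1}\tau;Q,z).
\]
In particular, $L(Q,z)_d=z^{-d}L(Q,1)_d$.
\item We have $L(\tau;Q,z)1\in1+H_{\ge2}$.
\item If $\delta\in H_{\ge d}$ with $d\ge2$, then
\[
L(\tau+\delta;Q,z)\equiv L(\tau;Q,z)+z^{-1}(\delta_d\,*)\pmod{\fn_{d+1}}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \textbf{(Calabi--Yau)}, $\Mbar_{0,\ell+2}(X,\beta)$ has virtual dimension $n+\ell-1$. So a term involving $\psi^k$, and insertions from $\tau$ of degrees $j_1,\ldots,j_\ell$, raises degree by
\[
(k+1)+\sum_i(j_i-1).
\]
This proves (1) and (3). It also shows that a term of degree one has $k=\ell=0$. Since $\langle\alpha',1\rangle_{0,2,\beta}=0$, we obtain (2).
\end{proof}

Part (2) is the form in which we use the fact that spheres sweep out real codimension four. Indeed, the first non-constant term of $L(Q,z)1$ is $z^{-2}B(Q)$, where
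\begin{equation}\label{eq:B}
B(Q):=\sum_{\beta\ne0}Q^\beta\,\ev_*[\Mbar_{0,1}(X,\beta)]^{\vir}\in H^4(X;\Q)\power{\NE}.
\end{equation}

\section{Prescribing poles at roots of unity}\label{sec:glue}

\subsection{Coefficients}

Let $I$ be either $I_\infty:=\{1,2,3,\ldots\}$ or $I_p:=\{1,p,p^2,\ldots\}$. Let $\mu_I\subset\overline{\Q}_p$ be the set of roots of unity whose order lies in $I$. The letter $m$ always denotes the order of the root of unity $\xi$.

Let $A$ be a $\Q_p$-algebra with $\Q_p$-algebra endomorphisms $\Psi^k$ for $k\in I$, such that $\Psi^1=\mathrm{id}$ and $\Psi^k\Psi^l=\Psi^{kl}$. Let $M=\NE\times\Z_{\ge0}^r$ for some $r\ge0$. We set $\Lambda:=A\power{M}$, and let $\Lambda_+$ be the ideal of series with no constant term. We extend $\Psi^k$ to $\Lambda$ by raising monomials to the $k$th power, and to $H\otimes\Lambda$ by letting it act on $H$ as $k^{\deg}$.

Let $\cA_I:=\Q_p[q,(1-q^k)^{-1}:k\in I]$. A \emph{rational series} is an element $f$ of $(A\otimes\cA_I)\power{M}$. Its \emph{expansion at $\xi$} is $f^\xi(z):=f(\xi e^{-z})$. This is a series over $M$ whose coefficients are Laurent series in $z$ over $A\otimes\Q_p(\xi)$. We call such a series \emph{regular} if it contains no negative powers of $z$.

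\begin{defn}
A \emph{background} consists of a class $\tau^*\in H_{\ge2}\otimes\Lambda$ and, for each $\xi\in\mu_I$, a Laurent series $D_\xi(z)\in1+H_{\ge2}$ of the above kind, satisfying:
\begin{itemize}
\item[] \textbf{(Equivariant)} the map $\xi\mapsto D_\xi$ commutes with $\mathrm{Gal}(\overline{\Q}_p/\Q_p)$;
\item[] \textbf{(Regular)} $D_\xi(z)\cdot\exp\big(\Psi^m\tau^*/(m^2z)\big)$ is regular.
\end{itemize}
A \emph{parameter} is an element $\tau\in\tau^*+H_{\ge2}\otimes\Lambda_+$. Given a parameter, we set
\[
g_\xi(\tau):=D_\xi(z)\cdot L\big(m^{-1}\Psi^m\tau;\,Q^m,\,mz\big)\ \in\ 1+\fn .
\]
\end{defn}

\subsection{The solution and its constraint}

\begin{lem}\label{lem:exist}
For each parameter $\tau$, there is a unique rational series $S(\tau)\in1+\fn$ which takes the value $1$ at $q=\infty$, such that $g_\xi(\tau)^{-1}S(\tau)^\xi$ is regular for every $\xi\in\mu_I$.
\end{lem}

\begin{proof}
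We solve $S^\xi=g_\xi R_\xi$, with $R_\xi\in1+\fn$ regular, one degree at a time. In degree $d$ the equation is
\begin{equation}\label{eq:rec}
S_d^\xi=g_{\xi,d}+\sum_{0<i<d}g_{\xi,i}R_{\xi,d-i}+R_{\xi,d}.
\end{equation}
It prescribes the principal part of $S_d$ at each $\xi$, in a Galois-equivariant way, and then determines $R_{\xi,d}$.

By \textbf{(Regular)}, $g_\xi$ is regular modulo the monomials divisible by the $m$th power of a non-constant monomial. A given monomial is of this form for only finitely many $m$. So for each coefficient of $S_d$, only finitely many of the prescribed principal parts are non-zero. By partial fractions, there is a unique rational function which has these principal parts and vanishes at infinity.
\end{proof}

We call $S(\tau)$ the \emph{solution}, and define its \emph{constraint} to be
\[
t(\tau):=\lim_{q\to\infty}(1-q)\big(S(\tau)1-1\big).
\]

\begin{lem}\label{lem:linear}
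The map $\tau\mapsto t(\tau)$ is a bijection from the set of parameters to $H_{\ge2}\otimes\Lambda_+$. For $d\ge2$, we have $\tau-\tau'\in H_{\ge d}$ if and only if $t(\tau)-t(\tau')\in H_{\ge d}$. In that case $S(\tau)-S(\tau')\in\fn_d$, and the class $e:=t(\tau)_d-t(\tau')_d$ satisfies
\begin{align}
(\tau-\tau')_d&=\sum_{k\in I}\frac{\Psi^ke}{k^2},\label{eq:taue}\\
\big(S(\tau)1-S(\tau')1\big)_d&=\sum_{k\in I}\frac{\Psi^ke}{k(1-q^k)}.\label{eq:Se}
\end{align}
\end{lem}

\begin{proof}
Each $g_\xi$ is regular modulo $\Lambda_+$, so $S\equiv1$ modulo $\Lambda_+$. Lemma \ref{lem:dim}(2) gives $g_{\xi,1}1=0$, so $S_11=0$. Hence $t(\tau)\in H_{\ge2}\otimes\Lambda_+$.

Suppose that $\delta:=\tau-\tau'\in H_{\ge d}$. By Lemma \ref{lem:dim}(3), the difference $g_\xi(\tau)-g_\xi(\tau')$ lies in $\fn_d$, and its component of degree $d$ sends $1$ to $\Psi^m\delta_d/(m^2z)$. By \eqref{eq:rec}, $S(\tau)-S(\tau')\in\fn_d$, and the left side of \eqref{eq:Se} has principal part $\Psi^m\delta_d/(m^2z)$ at $\xi$.

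M\"obius inversion gives a unique $e'\in H_d\otimes\Lambda_+$ with $\delta_d=\sum_{k\in I}\Psi^ke'/k^2$. The right side of \eqref{eq:Se}, formed with $e'$, vanishes at infinity. Its principal part at $\xi$ is
\[
\sum_{k\in I,\ m\mid k}\frac{\Psi^ke'}{k^2z}=\frac{\Psi^m\delta_d}{m^2z}.
\]
So \eqref{eq:Se} holds with $e'$. Multiplying by $1-q$ and letting $q\to\infty$ gives $e'=e$.

Thus changing $\tau$ in degrees $\ge d$ leaves $t(\tau)$ unchanged in degrees $<d$, and changes $t(\tau)_d$ by an invertible linear function of $\delta_d$. The remaining claims follow by induction on $d$.
\end{proof}

\subsection{Tameness}

In this subsection $A=\Q_p$. For $f\in\cA_I$, let $\|f\|$ be the supremum of the $p$-adic absolute values of its Taylor coefficients at $q=0$. If $f=F/G$ with $G$ a product of cyclotomic polynomials, then $\|f\|=\|F\|$, because $G$ is a unit in $\Z\power{q}$.

The next definition allows us to prove both parts of Theorem \ref{thm:main} at once.

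\begin{defn}
Fix a homogeneous basis of $H^\circ$. Consider a series over $M$ whose coefficients are vectors or matrices with entries in a normed ring. If $p>n$, we call it \emph{tame} when all these entries have norm $\le1$. If $p\le n$, we call it \emph{tame} when their norms are bounded.
\end{defn}

Sums, products and homogeneous components of tame series are tame. So are inverses of tame elements of $1+\fn$, and exponentials of tame elements of $\fn$, since $\fn^{n+1}=0$. Moreover, $\Psi^k/k^2$ multiplies the coefficients of a class of degree $d\ge2$ by the integer $k^{d-2}$. Therefore, in \eqref{eq:taue},
\begin{equation}\label{eq:tameiff}
e\text{ is tame}\iff(\tau-\tau')_d\text{ is tame}.
\end{equation}

\begin{lem}\label{lem:local}
Consider a background with $I=I_p$, and a parameter $\tau$. Suppose there is a tame $Y\in1+\fn\otimes\cA_{I_\infty}\power{M}$ such that $g_\xi(\tau)^{-1}Y^\xi$ is regular for every $\xi\in\mu_{I_p}$. Then $S(\tau)$ and $t(\tau)$ are tame.
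\end{lem}

\begin{proof}
For $f\in\cA_{I_\infty}$, let $\Pi f$ be the sum of its principal parts at the points of $\mu_{I_p}$. We claim that $\|\Pi f\|\le\|f\|$. Write $f=F/(G_1G_2)$, where $G_1$ is a product of cyclotomic polynomials whose orders are powers of $p$, and $G_2$ is a product of other cyclotomic polynomials. These are monic and coprime modulo $p$. So $u_1G_1+u_2G_2=1$ for some $u_1,u_2\in\Z_p[q]$. Then $G_1\Pi f$ is the remainder of $u_2F$ modulo $G_1$, which proves the claim.

The series $R:=S^{-1}Y$ has no poles on $\mu_{I_p}$, and
\[
S_d+R_d=Y_d-\sum_{0<i<d}S_iR_{d-i}.
\]
Applying $\Pi$ to the right side gives $S_d$. By induction, $S_d$ and $R_d$ are tame. Finally, each entry of $t(\tau)$ is, up to sign, a coefficient of the numerator of an entry of $S-1$.
\end{proof}

\section{Counting orbits of marked points}\label{sec:orbits}

In this section $A=\Q_p$ and $I=I_\infty$.

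\subsection{Integrality}

We identify $K^0(X)\otimes\Q_p$ with $H$ by the Chern character, where $K^0$ is topological $K$-theory. Let $K^\circ\subset H$ be the image of $K^0(X)\otimes\Z_p$. If $p>n$, then $K^\circ=H^\circ$. Indeed, the denominators of $\ch$ divide $n!$, and the $p$-local Atiyah--Hirzebruch spectral sequence degenerates because its first possible differential has length $2p-1>2n$.

For $t\in H\otimes\Lambda_+$, the permutation-equivariant $J$-function \cite{G2} is
\begin{equation}\label{eq:J}
J(t):=1-q+t+\sum_{\beta,\ell}Q^\beta\left[(\ev_0)_*\left(\frac{\mathcal{O}^{\vir}\otimes\ev_1^*t\otimes\cdots\otimes\ev_\ell^*t}{1-q\,\mathbb{L}_0}\right)\right]^{\Sym(\ell)}.
\end{equation}
The sum is over the spaces of stable maps $\Mbar_{0,1+\ell}(X,\beta)$. Here $\mathcal{O}^{\vir}$ is the virtual structure sheaf \cite{Lee}, and $\mathbb{L}_0$ is the cotangent line at the zeroth point. The formula is to be read literally when the coefficients of $t$ are vector bundles. Each coefficient of $J(t)$ is a polynomial in finitely many coefficients of $t$, and this defines $J(t)$ in general.

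\begin{lem}\label{lem:Jint}
If the coefficients of $t$ lie in $K^\circ$, then so do those of the Taylor expansion of $J(t)$ at $q=0$.
\end{lem}

\begin{proof}
Suppose first that the coefficients of $t$ are vector bundles. Pushing $\mathcal{O}^{\vir}\otimes\mathbb{L}_0^k$ forward to $X\times X^\ell$ gives a $\Sym(\ell)$-equivariant $K$-class. We multiply it by $t^{\boxtimes\ell}$ and push forward to $X$. Each coefficient of the result lies in the tensor product of $K^0(X)$ with the representation ring of $\Sym(\ell)$, so its invariant part lies in $K^0(X)$.

Any $K$-class becomes the class of a vector bundle after adding a trivial bundle of rank $p^N$, for $N$ large. So classes of vector bundles are dense in $K^\circ$, and the general case follows by continuity.
\end{proof}

\subsection{The Todd background}

Let $f(l)$ be a quasi-polynomial, that is, a finite sum of products of polynomials and periodic functions. Then $\sum_{l\ge1}f(l)e^{-lu}$ is a rational function of $e^{-u}$. We define $\sum'_lf(l)$ to be the constant term of its Laurent expansion in $u$, and apply $\sum'$ to power series in $z$ coefficient by coefficient. Rescaling $u$ does not change the constant term, so
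\begin{equation}\label{eq:rescale}
\rsum_{k\mid l}f(l)=\rsum_lf(kl).
\end{equation}
We also have $\sum'_ll^r=\zeta(-r)$ for $r\ge0$. Differentiating the geometric series with respect to $u$ gives
\begin{equation}\label{eq:geom}
\Big(\frac{q^k}{1-q^k}\Big)^{\xi}=\frac{[m\mid k]}{kz}+\rsum_l\xi^{kl}e^{-klz},
\end{equation}
where $[m\mid k]$ is $1$ if $m$ divides $k$, and $0$ otherwise.

For $j\ge1$, let $\Li_{1-j}(v):=\sum_{k\ge1}k^{j-1}v^k$. Then $(1-v)^j\Li_{1-j}(v)$ is a polynomial with integer coefficients, whose value at $v=1$ is $(j-1)!$. Let $\lambda_j(\xi;w)$ be the Laurent series of $\Li_{1-j}(\xi e^{-w})$ at $w=0$, with its principal part removed. That principal part is $(j-1)!/w^j$ if $\xi=1$, and zero otherwise. We have $\lambda_j(1;0)=\zeta(1-j)$.

\begin{defn}
The \emph{Todd background} is given by $\tau^{\td}:=-\sum_{j\ge2}\zeta(2-j)\kappa_j$ and
\begin{equation}\label{eq:Dtd}
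D^{\td}_\xi(z):=\exp\sum_{j\ge2}\kappa_j\Big(\frac{m^{j-2}\zeta(2-j)}{z}+\rsum_l\lambda_j(\xi^l;lz)\Big).
\end{equation}
We write $S^{\td}$ and $t^{\td}$ for its solutions and constraints.
\end{defn}

Let $\mathcal{C}$ be Givental's cone for the cohomological Gromov--Witten theory of $X$, with the sign of $z$ reversed. We need only the following property \cite{G1,CG2}. If $v\in1+H_{\ge1}\power{z}$, then $zL(\tau;Q,z)v$ lies on $\mathcal{C}$, and the tangent space at this point is $L(\tau;Q,z)H\power{z}$.

The next theorem is the sufficiency half of the adelic characterization \cite{GT,G2}, combined with the Hirzebruch--Riemann--Roch theorem for `fake' quantum $K$-theory \cite{CG1}. It also holds over $\Lambda[\eta]/(\eta^2)$, where $\eta$ is added to $\Lambda_+$ and $\Psi^k\eta=\eta^k$.\footnote{The references work over $\lambda$-algebras. Our Adams operations are trivial on scalars, so one may pass to complex coefficients by choosing an isomorphism $\overline{\Q}_p\simeq\mathbb{C}$.}

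\begin{thm}[Givental, Givental--Tonita, Coates--Givental]\label{thm:adelic}
Let $f$ be an $H$-valued rational series with $f\equiv1-q$ modulo $\Lambda_+$, such that $f-(1-q)$ has a finite limit $t$ at $q=\infty$. Suppose that:
\begin{enumerate}
\item $(D_1^{\td})^{-1}f^1$ lies on $\mathcal{C}$, with tangent space $\mathcal{T}(z)$;
\item for each root of unity $\xi\ne1$, the series $(D_\xi^{\td})^{-1}f^\xi$ lies in the span of $(\Psi^m\mathcal{T})(m^2z)$ over the ring of regular series, where $\Psi^m$ acts on $H$ and $\Lambda$.
\end{enumerate}
Then $f=J(t)$.
\end{thm}

\begin{rmk}
We explain how the notation compares with that of the references. They use the local coordinate $(q/\xi)^m$, on which $\Psi^m$ also acts; this accounts for the argument $m^2z$. The fake cone is $\triangle\mathcal{C}$, and the condition at $\xi$ involves a further multiplier $\triangle_\xi$. Let $x$ run over the Chern roots of $TX$. Then $\triangle$ and $\triangle_\xi$ are the Euler--Maclaurin expansions of
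\[
\prod_x\prod_{l\ge1}\frac{x+lz}{1-e^{-x-lz}}\qquad\text{and}\qquad\prod_x\prod_{l\ge1}\frac{1-e^{-mx-m^2lz}}{1-\xi^le^{-x-lz}} .
\]
In $\triangle_\xi\cdot\Psi^m\triangle$, the numerators of the second product cancel. Up to scalars, what remains is the product of $(1-\xi^le^{-x-lz})^{-1}$ over $m\nmid l$, and of $(x+lz)/(1-e^{-x-lz})$ over $m\mid l$. Its expansion is \eqref{eq:Dtd}, up to an invertible scalar power series in $z$, which is immaterial. There is no term with $j=1$, by \textbf{(Calabi--Yau)}.

Such products are normalized in more than one way in the literature. For the definition \eqref{eq:J} the range is $l\ge1$. This gives $D^{\td}_\xi(z)D^{\td}_{1/\xi}(-z)=\td(X)^{-1}$, as is needed to match the Euler pairing with the Poincar\'e pairing.
\end{rmk}

\begin{prop}\label{prop:td}
If $t^{\td}(\tau)$ is tame, then so is $S^{\td}(\tau)$.
\end{prop}

\begin{proof}
Write $S=S^{\td}(\tau)$ and $t=t^{\td}(\tau)$. Given $\alpha\in H$, we apply Theorem \ref{thm:adelic} to
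\[
f:=(1-q)\,S1+\eta\,S\alpha .
\]
By Lemma \ref{lem:exist}, $(D_1^{\td})^{-1}f^1$ is the sum of a point $zL(\tau;Q,z)v$ as above and $\eta$ times a tangent vector at that point. So it lies on $\mathcal{C}$, and its tangent space is $L(\tau;Q,z)H\power{z}$ modulo $\eta$. For $m>1$, the operation $\Psi^m$ kills $\eta$. By Lemma \ref{lem:dim}(1), the span in condition (2) is therefore $L(m^{-1}\Psi^m\tau;Q^m,mz)H\power{z}$. So condition (2) also follows from Lemma \ref{lem:exist}. We conclude that
\[
(1-q)\,S1+\eta\,S\alpha=J(t+\eta\alpha).
\]
By Lemma \ref{lem:Jint}, if the coefficients of $t$ lie in $K^\circ$, then the Taylor coefficients of $S$ preserve $K^\circ$. This proves the result for $p>n$.

Now let $p\le n$, and write $t=p^{-C}t'$, where the coefficients of $t'$ lie in $K^\circ$. For $c\in\Q_p$, let $S^{(c)}$ be the solution with constraint $ct'$. The recursions in Lemmas \ref{lem:exist} and \ref{lem:linear} have at most $n$ steps. Each step uses only $\Q_p$-linear operations and products of boundedly many factors. So $S^{(c)}$ is polynomial in $c$, of degree bounded in terms of $n$ alone. Its Taylor coefficients preserve $K^\circ$ for all $c\in\Z$. By Lagrange interpolation, they are bounded for $c=p^{-C}$.
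\end{proof}

\section{Cancelling the Todd class}\label{sec:todd}

Every parameter for the Todd background has constant term $\tau^{\td}$. To reach $\tau=0$, we add further auxiliary marked points, weighted by variables $\varepsilon_i$, and then set these variables equal to roots of unity of order prime to $p$.

Fix an integer $a>1$ prime to $p$. If $p>n$, we take $a$ to be a primitive root modulo $p$. The classes
\[
E_j:=\frac{\kappa_j}{a^{j-1}-1},\qquad 2\le j\le n,
\]
are then tame. We set $\chi(l):=1-a\cdot[a\mid l]$.

\begin{defn}
The \emph{balanced background} has $A=\Q_p$, $M=\NE$, $I=I_p$, $\tau^*=0$ and
\[
D^\chi_\xi(z):=\exp\Big(\sum_{j\ge2}a^{j-1}E_j\rsum_l\chi(l)\lambda_j(\xi^l;lz)\Big).
\]
We write $S^\chi$ and $t^\chi$ for its solutions and constraints.
\end{defn}

Note that $D^\chi_\xi$ is itself regular. The aim of this section is to prove:

\begin{prop}\label{prop:bal}
If $t^\chi(\tau)$ is tame, then so is $S^\chi(\tau)$.
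\end{prop}

\subsection{An interpolating background}

Let $\cR$ be the ring of symmetric elements of
\[
\Q_p\big[\varepsilon_i,\ (1-\varepsilon_i^k)^{-1}:\ 1\le i\le a-1,\ k\in I_p\big],
\]
with $\Psi^k\varepsilon_i=\varepsilon_i^k$. We define a background with $A=\cR$, $M=\NE$ and $I=I_p$, by
\begin{align*}
\tau^\varepsilon&:=\tau^{\td}+\sum_{i,j}E_j\,\Li_{2-j}(\varepsilon_i),\\
D^\varepsilon_\xi&:=D^{\td}_\xi\cdot\exp\Big(-\sum_{i,j}E_j\Big(\frac{m^{j-2}\Li_{2-j}(\varepsilon_i^m)}{z}+\rsum_l\Li_{1-j}(\varepsilon_i\xi^le^{-lz})\Big)\Big).
\end{align*}
The coefficient of each power of $z$ is symmetric and rational in the $\varepsilon_i$, with denominator dividing a power of $\prod_i(1-\varepsilon_i^m)$. The conditions \textbf{(Equivariant)} and \textbf{(Regular)} follow directly from the formulae.

Let $\omega$ be a primitive $a$th root of unity. We have two homomorphisms
\[
\Q_p\power{\NE\times\Z_{\ge0}^{a-1}}\xleftarrow{\ \iota\ }\cR\power{\NE}\xrightarrow{\ \pi\ }\Q_p\power{\NE},
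\]
where $\iota$ is Taylor expansion at $\varepsilon=0$, and $\pi$ sets $\varepsilon_i=\omega^i$. The $\omega^i$ are permuted by the Galois group, and by raising to the $p$th power. So $\pi$ does take values in $\Q_p\power{\NE}$, and both maps commute with the $\Psi^k$. By uniqueness in Lemma \ref{lem:exist}, both carry solutions to solutions and constraints to constraints.

\begin{lem}\label{lem:twomaps}
\begin{enumerate}
\item If $f$ is a rational series over $\cR$ and $\iota(f)$ is tame, then $\pi(f)$ is tame.
\item We have $\iota(D^\varepsilon_\xi)=(\Theta^\xi)^{-1}D^{\td}_\xi$, where $\Theta$ is the tame series
\[
\Theta:=\exp\Big(\sum_{i,j}\sum_{k\ge1}E_j\,k^{j-1}\varepsilon_i^k\,\frac{q^k}{1-q^k}\Big).
\]
\item We have $\pi(\tau^\varepsilon)=0$ and $\pi(D^\varepsilon_\xi)=D^\chi_\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), write an element of $\cR$ as $F(\varepsilon)/\prod_i(1-\varepsilon_i^k)^N$, with $k\in I_p$. Any bound on its Taylor coefficients also bounds the coefficients of $F$. Each $1-\omega^{ik}$ is a $p$-adic unit, so the same bound holds for its image under $\pi$. We apply this to each Taylor coefficient of $f$ in $q$.

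Part (2) follows from \eqref{eq:geom} by summing over $k$.

For (3), we use the identity $\sum_{i=0}^{a-1}\Li_{1-j}(\omega^iv)=a^j\Li_{1-j}(v^a)$. Removing principal parts, we obtain
\begin{equation}\label{eq:dist}
\sum_{i=1}^{a-1}\Li_{1-j}(\omega^i\xi e^{-w})=a^j\lambda_j(\xi^a;aw)-\lambda_j(\xi;w)\qquad(\xi\in\mu_{I_p},\ j\ge1).
\end{equation}
In particular, $\sum_{i=1}^{a-1}\Li_{2-j}(\omega^i)=(a^{j-1}-1)\zeta(2-j)$ for $j\ge2$. Hence $\pi(\tau^\varepsilon)=0$, and the $1/z$ term of $\log\pi(D^\varepsilon_\xi)$ vanishes. By \eqref{eq:dist}, what remains of this logarithm is
\[
\sum_jE_j\rsum_l\Big(a^{j-1}\lambda_j(\xi^l;lz)-a^j\lambda_j(\xi^{al};alz)\Big).
\]
This equals $\log D^\chi_\xi$, by \eqref{eq:rescale}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bal}}

Let $t:=t^\chi(\tau)$. By Lemma \ref{lem:linear}, there is a parameter $\tilde\tau$ for the background over $\cR$ whose constraint is $t$. Its image under $\pi$ has constraint $t$, so it equals $\tau$.

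Write $S^\iota$ and $t^\iota$ for the solutions and constraints of the image of this background under $\iota$, and set $\theta:=\iota(\tilde\tau)$. Then $t^\iota(\theta)=t$ is tame. By Lemma \ref{lem:twomaps}(1), it suffices to prove that $S^\iota(\theta)$ is tame.

Over $\Lambda=\Q_p\power{\NE\times\Z_{\ge0}^{a-1}}$, we have $\iota(\tau^\varepsilon)\equiv\tau^{\td}$ modulo $\Lambda_+$. So this background has the same parameters as the Todd background. For any such parameter $\theta'$,
\begin{equation}\label{eq:implies}
t^{\td}(\theta')\text{ is tame}\ \Longrightarrow\ S^\iota(\theta')\text{ and }t^\iota(\theta')\text{ are tame}.
\end{equation}
Indeed, by Proposition \ref{prop:td} and Lemma \ref{lem:twomaps}(2), we may apply Lemma \ref{lem:local} with $Y=\Theta^{-1}S^{\td}(\theta')$.

It remains to show that $t^{\td}(\theta)$ is tame. Let $d\ge2$, and suppose that its components of degree $<d$ are tame. Choose $\theta'$ so that $t^{\td}(\theta')$ is the sum of those components. Then $\theta-\theta'\in H_{\ge d}$. By \eqref{eq:implies}, the difference $t^\iota(\theta)_d-t^\iota(\theta')_d$ is tame. Applying \eqref{eq:tameiff} with $I=I_p$ shows that $(\theta-\theta')_d$ is tame. Applying it with $I=I_\infty$ shows that $t^{\td}(\theta)_d$ is tame. This completes the induction. \qed

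\section{The Frobenius}\label{sec:proof}

From now on we use only the balanced background, and drop the superscript $\chi$.

\subsection{Functions on the residue disc}

Let
\[
\cB:=\Z_p\power{q-1}\big[p^{-1},\ (1-q^k)^{-1}:k\in I_p\big].
\]
Its elements have expansions $f^\xi$ at every $\xi\in\mu_{I_p}$, because $|\xi-1|<1$. If $f=F/(q^k-1)^N$ with $F\in\Z_p\power{q-1}[p^{-1}]$, let $\|f\|$ be the largest absolute value of a coefficient of $F$. Since $\mathbb{F}_p\power{q-1}$ is a domain, this is a well-defined multiplicative norm. It extends the norm on $\cA_{I_p}$.

\begin{lem}\label{lem:weier}
Let $f\in\cB$. Then $|\sum_{\xi\in\mu_{I_p}}\mathrm{Res}_{q=\xi}f\,dq|\le\|f\|$. If $f^\xi$ is regular for every $\xi\in\mu_{I_p}$, then $|f(1)|\le\|f\|$.
\end{lem}

\begin{proof}
Write $f=F/G$ with $G=(q^k-1)^N$. Weierstrass division gives $F=GF_1+F_2$, where $F_2$ is a polynomial of degree less than that of $G$, and $\|F_1\|,\|F_2\|\le\|f\|$. The sum of the residues is the coefficient of $q^{kN-1}$ in $F_2$. If there are no poles, then $F_2=0$ and $f=F_1$.
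\end{proof}

Consider operators $V(z)\in1+\fn$ such that each $V_d$ has a pole of order $\le d$ at $z=0$. They form a group. We define the \emph{leading term} of $V$ to be $\sum_d(z^dV_d)|_{z=0}$. This is multiplicative, and it equals $1$ when $V$ is regular.

\begin{lem}\label{lem:gamma}
There is a tame class $\Gamma(q)\in1+H_{\ge2}\otimes\cB$ such that:
\begin{enumerate}
\item $\Gamma^\xi(z)\cdot D_{\xi^p}(pz)=D_\xi(z)$ for every $\xi\in\mu_{I_p}\setminus\{1\}$;
\item $\Gamma^1$ lies in the group just described, and has leading term $\Gamma_p(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use a classical measure from the construction of $p$-adic zeta functions, cf.\ \cite{Kob}. For a compact open set $W\subset\Z_p$, let $\nu(W):=\sum'_{l\in W}\chi(l)$. We have $\chi(l)=-\sum_{i=1}^{a-1}\omega^{il}$. So for $W=b+p^N\Z_p$, with $1\le b\le p^N$, and for $r\ge1$,
\[
\nu(W)=-\sum_i\frac{\omega^{ib}}{1-\omega^{ip^N}},\qquad
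\rsum_{l\in W}\chi(l)(l-b)^r=-p^{Nr}\sum_i\omega^{ib}\,\Li_{-r}(\omega^{ip^N}).
\]
The first expression lies in $\Z_p$, so $\nu$ is a $\Z_p$-valued measure. The second lies in $p^{Nr}\Z_p$. Comparing with Riemann sums, we deduce that
\begin{equation}\label{eq:measure}
\int_{\Z_p}f\,d\nu=\rsum_l\chi(l)f(l)
\end{equation}
for every locally polynomial function $f$ on $\Z_p$. In particular,
\[
\int_{\Z_p^\times}l^r\,d\nu=(1-a^{r+1})(1-p^r)\zeta(-r)\qquad(r\ge0).
\]
Taking $r=(p-1)p^N-j$ and letting $N\to\infty$ gives
\begin{equation}\label{eq:zetap}
\int_{\Z_p^\times}l^{-j}\,d\nu=(1-a^{1-j})\,\zeta_p(j).
\end{equation}

For $l\in\Z_p^\times$, the series $(1-q^l)/(1-q)$ is a unit of $\Z_p\power{q-1}$, and depends continuously on $l$. We may therefore define
\[
\gamma_j(q):=\int_{\Z_p^\times}\Li_{1-j}(q^l)\,d\nu(l)\ \in\ (1-q)^{-j}\Z_p\power{q-1},\qquad
\Gamma(q):=\exp\Big(\sum_{j\ge2}a^{j-1}E_j\,\gamma_j(q)\Big).
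\]
The class $\Gamma$ is tame. By \eqref{eq:zetap}, the value of $(1-q)^j\gamma_j$ at $q=1$ is $(j-1)!\,(1-a^{1-j})\zeta_p(j)$. Since $a^{j-1}(1-a^{1-j})E_j=\kappa_j$, this proves (2).

Expansion at $\xi$ is continuous on $\Z_p\power{q-1}$, so it commutes with the integral. If $\xi\ne1$, then $\xi^l\ne1$ for all $l\in\Z_p^\times$. Using \eqref{eq:measure}, \eqref{eq:rescale} and $\chi(pl)=\chi(l)$, we find
\[
\gamma_j^\xi(z)=\rsum_{p\nmid l}\chi(l)\lambda_j(\xi^l;lz)=\rsum_l\chi(l)\lambda_j(\xi^l;lz)-\rsum_l\chi(l)\lambda_j(\xi^{pl};lpz).
\]
This proves (1).
\end{proof}

\subsection{Cancellation of poles}

For a solution $S=S(\tau)$, we define
\[
U(\tau):=S(Q,q)^{-1}\cdot\Gamma(q)\cdot S(Q^p,q^p)\ \in\ 1+\fn\otimes\cB\power{\NE}.
\]
If $S(\tau)$ is tame, then so is $U(\tau)$.

\begin{lem}\label{lem:cancel}
For each $d$, the series $(1-q)^dU(0)_d$ is regular at every point of $\mu_{I_p}$, and its value at $q=1$ is $T_d$.
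\end{lem}

\begin{proof}
Let $S=S(0)$. If $\xi\ne1$, then $\xi^p$ has order $m/p$. By Lemma \ref{lem:exist}, there are regular $R,R'\in1+\fn$ with
\begin{align*}
S(Q,\xi e^{-z})&=D_\xi(z)\,L(Q^m,mz)\,R,\\
S(Q^p,\xi^pe^{-pz})&=D_{\xi^p}(pz)\,L(Q^m,mz)\,R'.
\end{align*}
By Lemma \ref{lem:gamma}(1), $U(0)^\xi=R^{-1}R'$ is regular.

At $\xi=1$ we have instead
\[
U(0)^1=R^{-1}\,L(Q,z)^{-1}\,D_1(z)^{-1}\,\Gamma^1(z)\,D_1(pz)\,L(Q^p,pz)\,R',
\]
again with $R$ and $R'$ regular. The series $D_1$ is also regular. By Lemmas \ref{lem:dim}(1) and \ref{lem:gamma}(2), each factor has a leading term, and the product of these is \eqref{eq:T}. The result follows because $1-q=z+O(z^2)$.
\end{proof}

\begin{prop}\label{prop:t0}
The constraint $t(0)$ is tame.
\end{prop}

\begin{proof}
Choose $s\ge1$ and a monic polynomial $P\in\Z[q]$ of degree $p^s-1$, divisible both by $(q-1)^n$ and by $q^{p^{s-1}}-1$. This is possible for $s$ large. If $p>n$, we take $s=1$ and $P=(q-1)^{p-1}$. For $f\in\cB$, set
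\[
\rho(f):=\sum_{\xi\in\mu_{I_p}}\mathrm{Res}_{q=\xi}\,P(q)f(q)\,dq.
\]
Then $|\rho(f)|\le\|f\|$ by Lemma \ref{lem:weier}, and $\rho(U(0))=0$ by Lemma \ref{lem:cancel}. Moreover,
\begin{equation}\label{eq:rho}
\rho\Big(\frac1{1-q^{p^r}}\Big)=\begin{cases}-1&\text{if }r=s,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, $P/(1-q^{p^r})$ is a polynomial if $r<s$. At infinity it is $-q^{-1}+O(q^{-2})$ if $r=s$, and $O(q^{-2})$ if $r>s$.

Let $d\ge2$, and suppose that the components of $t(0)$ of degree $<d$ are tame. Choose $\tau'$ so that $t(\tau')$ is the sum of those components. By Proposition \ref{prop:bal}, $S(\tau')$ is tame, and hence so is $U(\tau')$.

Let $e:=t(0)_d$. By Lemma \ref{lem:linear}, the difference $S(0)-S(\tau')$ lies in $\fn_d$, and its component of degree $d$ sends $1$ to
\[
f(Q,q)=\sum_{r\ge0}p^{r(d-1)}\,\frac{e(Q^{p^r})}{1-q^{p^r}}.
\]
All the factors of $U$ lie in $1+\fn$. Therefore
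\begin{align*}
\big(U(\tau')1-U(0)1\big)_d&=f(Q,q)-f(Q^p,q^p)\\
&=\frac{e(Q)}{1-q}+(p^{d-1}-1)\sum_{r\ge1}p^{(r-1)(d-1)}\,\frac{e(Q^{p^r})}{1-q^{p^r}}.
\end{align*}
Applying $\rho$ and using \eqref{eq:rho}, we obtain
\[
\rho\big((U(\tau')1)_d\big)=-(p^{d-1}-1)\,p^{(s-1)(d-1)}\,e(Q^{p^s}).
\]
The left side is tame. Because $d\ge2$, the constant on the right is non-zero, and it is a unit when $s=1$. The map $\beta\mapsto p^s\beta$ is injective on $\NE$, so $e$ is tame. This completes the induction.
\end{proof}

\begin{rmk}
Solving \eqref{eq:rec} in degree two gives $t(0)_2=-B(Q)+p^{-2}B(Q^p)$, with $B$ as in \eqref{eq:B}. To leading order, then, the auxiliary marked points subtract the class swept out by the spheres, with $p$-fold covers removed.
\end{rmk}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:t0} and \ref{prop:bal}, the solution $S(0)$ is tame. Hence $(1-q)^dU(0)_d$ is tame for each $d$. By Lemmas \ref{lem:cancel} and \ref{lem:weier}, its value $T_d$ at $q=1$ is tame. This is the assertion of the theorem.
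\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FL}]
Equation \eqref{eq:qde} at $z=1$, and its image under $\sigma$ at $z=p$, give the operator identities
\begin{align*}
(\partial_h+h\cup)\circ L(Q,1)&=L(Q,1)\circ\nabla_h,\\
(\partial_h+h\cup)\circ L(Q^p,p)&=L(Q^p,p)\circ\big(\partial_h+\sigma(h*)\big).
\end{align*}
The class $\Gamma_p(X)$ commutes with $\partial_h+h\cup$, so
\begin{equation}\label{eq:gauge}
\nabla_h\circ T=T\circ\big(\partial_h+\sigma(h*)\big).
\end{equation}
Now $\partial_h\circ\sigma=p\,\sigma\circ\partial_h$, and $h*$ has degree one. It follows that $\varphi:=T\circ p^{n-\deg}\circ\sigma$ satisfies \textbf{(Horizontal)}. Since $T\in1+\fn$ is tame, it is invertible on $\cH[1/p]$. So $\varphi$ is a Frobenius structure, and it has the stated constant term.

For uniqueness, conjugate the difference of two such structures by $L(Q,1)$, and write the result as $\sum_{\beta\ne0}V_\beta Q^\beta\circ\sigma$. The condition \textbf{(Horizontal)} becomes
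\[
(h\cdot\beta)V_\beta+hV_\beta-pV_\beta h=0.
\]
The operator $V\mapsto hV-pVh$ is nilpotent. Taking $h$ ample shows that $V_\beta=0$.

Suppose that $p>n$. The degree-one part of \eqref{eq:gauge} is $\partial_hT_1=\sigma(h*)-(h*)$. Thus
\[
(h*)=(h\cup)-\sum_{r\ge0}\sigma^r(\partial_hT_1)
\]
preserves $\cH$, and so $\nabla_hF^i\subset F^{i-1}$. If $\alpha\in H^\circ$ has degree $n-i$, then $p^{-i}\varphi(\alpha)=T\alpha$. Since $T$ is an automorphism of $\cH$, this proves \textbf{(Strongly divisible)}.

Finally, we reduce modulo $p$. Then $\partial_h$ commutes with $\sigma(h*)$, and $\partial_h^p=\partial_h$. We also have $(h*)^p=0$, because $p>n$. So the $p$-curvature of $\partial_h+\sigma(h*)$ is $-\sigma(h*)$, and \eqref{eq:gauge} gives \eqref{eq:katz}.
\end{proof}

\end{document}
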